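# The Komlós–Major–Tusnády approximation under a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the analytic Nagaev–Guivarc'h spectral hypothesis implies the almost sure invariance principle with the optimal error $O(\log n)$, in every dimension. No smoothness, non-lattice or regeneration assumption is needed. This proves the conjecture of Cuny, Dedecker, Korepanov and Merlevède for the doubling map and for nonuniformly expanding maps with exponential return times. The same rate follows for Axiom A diffeomorphisms and flows, the finite-horizon Lorentz gas, and products of random matrices. For Young towers with stretched exponential or polynomial moments we obtain the rates of the independent case, for vector-valued observables and for flows.

## 1. Introduction

An $\mathbb R^d$-valued process $S_n$ satisfies the *almost sure invariance principle* (ASIP) with rate $O(r_n)$ if, on an extension of the probability space, there is a Brownian motion $W$, possibly with degenerate covariance, such that $S_n=W_n+O(r_n)$ almost surely. For centred i.i.d. summands the optimal rates are $O(\log n)$ under an exponential moment and $o(n^{1/p})$ under a moment of order $p>2$. These results are due to Komlós, Major and Tusnády [KMT] for $d=1$, and to Einmahl [E] and Zaitsev [Z] for $d>1$.

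### Previous results

* Cuny and Merlevède [CM] embedded reverse martingales in Brownian motion and reached $n^{1/4}$, up to logarithms, for expanding maps. Gouëzel [G] obtained $o(n^{1/4+\epsilon})$ in $\mathbb R^d$ under a spectral hypothesis, without requiring analyticity. See also Melbourne and Nicol [MN1, MN2].
* Berkes, Liu and Wu [BLW] obtained $o(n^{1/p})$ for functionals of Bernoulli shifts; see [KW] for vectors. Their method was adapted to scalar observables of Young towers in [K, CDKM1, CDKM3].
* For towers whose return time has tails $e^{-cn^\gamma}$, Cuny, Dedecker, Korepanov and Merlevède [CDKM2] proved the scalar rate $O((\log n)^{1+1/\gamma})$. This gives $O((\log n)^2)$ for the doubling map. They conjectured $O(\log n)$ for that map and for all nonuniformly expanding maps with exponential tails.
* For products of random matrices, [CDM] gives $O((\log n)^3)$ under an exponential moment and $O((\log n)^2)$ for compact support.
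* Merlevède and Rio [MR] proved $O(\log n)$ for bounded functionals of geometrically ergodic Markov chains; see [BS] for multivariate regenerative processes. These proofs use exact regeneration, which the chain of inverse branches of an expanding map does not have.

To my knowledge these are the best available rates.

### The main theorem

Let $(\xi_k,X_k)$ be a *Markov additive process*: $\xi_k$ lies in a standard Borel space, $X_k\in\mathbb R^d$, and the law of $(\xi_k,X_k)$ given the past is a fixed kernel evaluated at $\xi_{k-1}$. Put
$$S_n=X_1+\dots+X_n,\qquad P_zg(x)=\mathbb E_x\big[e^{z\cdot X_1}g(\xi_1)\big].$$
We write $|\cdot|$ for the Euclidean norm, $z\cdot w=\sum z_iw_i$, $z^2=z\cdot z$, and $D_r$ for the complex ball $\{|z|<r\}$.

**Hypothesis (H).** There are a complex Banach space $\mathcal B$ of measurable functions and constants $K,\delta_0>0$, $\rho\in(0,1)$ such that:

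1. $1\in\mathcal B$, $\|1\|\le K$, and $\mathbb E|g(\xi_k)|\le K\|g\|$ for all $g\in\mathcal B$ and $k\ge0$.
2. $z\mapsto P_z$ is a holomorphic family of operators on $\mathcal B$, of norm at most $K$, on $D_{\delta_0}$.
3. $\|P_0^kg-\pi(g)1\|\le K\rho^k\|g\|$ for all $k\ge0$ and some linear form $\pi$.

Functions that agree almost everywhere for the law of every $\xi_k$ may be identified.

**Theorem A.** *Assume (H). Then $a=\lim \mathbb ES_n/n$ and $\Sigma=\lim\operatorname{Cov}(S_n)/n$ exist, and there are $C,c>0$ with the following properties.*

*(i) For each $n\ge2$ there is a Brownian motion $W$ with covariance $\Sigma$, independent of $\xi_0$, such that*
$$\mathbb E\exp\Big(c\max_{k\le n}|S_k-ka-W_k|\Big)\le n^C .$$

*(ii) There is a Brownian motion $W$ with covariance $\Sigma$ such that*
$$\limsup_{n\to\infty}\frac{|S_n-na-W_n|}{\log n}\le C\quad\text{a.s.}$$

*(iii) If the process is stationary and is extended to negative times, then (ii) also holds for $X_0+X_{-1}+\dots+X_{-n+1}$.*

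*If $\Sigma$ is invertible, $C$ and $c$ depend only on $d,K,\delta_0,\rho$ and a bound for $\|\Sigma^{-1}\|$.*

Part (iii) is the form needed for non-invertible maps. Suppose $T$ preserves a probability $\mu$ and has transfer operator $\mathcal L$. Then $\xi_{-k}=T^kx$ is a stationary Markov chain with kernel $\mathcal L$. For $X_k=\varphi(\xi_k)$ we have $P_zg=\mathcal L(e^{z\cdot\varphi}g)$, and the sums in (iii) are the Birkhoff sums of $\varphi$. So (H) holds whenever $\mathcal L$ satisfies condition 3 on a Banach algebra that embeds continuously in $L^1(\mu)$ and contains $1$ and the components of $\varphi$.

**The rate is sharp whenever $X_k$ is uniformly bounded and $\Sigma\ne0$.** Cut $[n,2n]$ into windows of length $\lceil\eta\log n\rceil$. On each window, the increment of $W$ exceeds $\|\Sigma\|^{1/2}\sqrt\eta\log n$ in norm with probability at least $n^{-1/2-o(1)}$. Almost surely this happens on some window for all large $n$. The increment of $S_k-ka$ there is $O(\eta\log n)$. Taking $\eta$ small shows that no coupling has error $o(\log n)$.

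### Young towers and flows

A measure-preserving map $F$ of a bounded metric probability space $(\Omega,m)$ is *Gibbs–Markov* here if the following holds. There is a countable partition, modulo null sets, each element $a$ of which is mapped bijectively onto $\Omega$. The inverse branches $g_a:\Omega\to a$ are uniform contractions. The transfer operator is $\mathcal Lf=\sum_aJ_a\,f\circ g_a$, with $\log J_a$ uniformly Lipschitz. All spaces are standard Borel.

A map $T$ of a bounded metric space is *nonuniformly expanding* if it has an induced map $F=T^\tau$ on a subset $\Omega$ such that:

* $F$ is Gibbs–Markov for some power $\operatorname{dist}^\eta$, $0<\eta\le1$, of the metric;
* $\tau$ is integrable and constant on partition elements;
* $\operatorname{dist}(T^kx,T^ky)\le C\operatorname{dist}(Fx,Fy)$ for $x,y\in a$ and $0\le k<\tau(a)$.

We use the $T$-invariant probability obtained from $m$. *Nonuniformly hyperbolic* is meant in the sense of Young [Y], as in conditions (A1)–(A4) of [MN1]. These include exponential contraction along stable leaves.

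**Theorem B.** *Let $T$ be nonuniformly expanding or nonuniformly hyperbolic, and let $\varphi$ be a mean-zero $\mathbb R^d$-valued Hölder observable. Its Birkhoff sums satisfy the ASIP with rate*

*(a) $O((\log n)^{1/\gamma})$, if $\int e^{c\tau^\gamma}dm<\infty$ for some $c>0$ and $\gamma\in(0,1]$;*

*(b) $o(n^{1/p})$, if $\int\tau^pdm<\infty$ for some $p>2$.*

*The same rates hold for suspension (semi)flows over $T$ with a Hölder roof $h$, $\inf h>0$, and for bounded mean-zero observables $\varphi$ such that $x\mapsto\int_0^{h(x)}\varphi(x,u)\,du$ is Hölder.*

The case $\gamma=1$ contains the conjecture of [CDKM2]. Part (b) was known for scalar observables of maps [CDKM1, CDKM3].

**Corollary C.** *After centring, the ASIP holds with rate $O(\log n)$ for:*

1. *Hölder observables of the doubling map, and observables of bounded variation of the uniformly expanding interval maps in [CM];*
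2. *Hölder observables on basic sets of Axiom A diffeomorphisms and flows, for equilibrium states of Hölder potentials;*
3. *the position in the planar periodic Lorentz gas with finite horizon;*
4. *$\log|g_n\cdots g_1v|$, where $v\neq0$ and the $g_i$ are i.i.d. invertible matrices whose law is strongly irreducible and proximal and has an exponential moment.*

### Method

We add independent Gaussian noise of variance $s\asymp\log n$ to the *positions* $S_t$. This noise does not accumulate, so it costs only $O(\log n)$. It allows us to discard all but the low frequencies, one block at a time. The joint density of all the block increments is then given, up to a small error in total variation, by an explicit integral (§3). A recursive saddle point argument estimates its conditional densities uniformly in the number of blocks (§4).

We then run the dyadic quantile construction of [KMT], coordinate by coordinate as in [E, Z], directly on the dependent process (§5). Gaussian isoperimetry turns the resulting family of couplings into one coupling with exponential tails (§6).

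Couplings are always realised by adjoining independent uniform random variables.

## 2. Set-up

### Reductions

By analytic perturbation theory (see [HH]), for $z$ near $0$,
$$\big\|P_z^kg-e^{k\Lambda(z)}\pi_z(g)h_z\big\|\le Ce^{-ck}\|g\|. \tag{2.1}$$
Here $\Lambda(z)\in\mathbb C$, $h_z\in\mathcal B$ and $\pi_z\in\mathcal B^*$ are bounded and holomorphic, with $\Lambda(0)=0$, $h_0=1$ and $\pi_0=\pi$. These objects come from resolvent integrals over fixed circles, so the neighbourhood and all bounds depend only on $d,K,\delta_0,\rho$. In particular,
$$\mathbb Ee^{z\cdot(S_{t+k}-S_t)}=e^{k\Lambda(z)}\pi_z(1)\,\mathbb Eh_z(\xi_t)+O(e^{-ck}). \tag{2.2}$$
Differentiating at $0$ gives $a=\nabla\Lambda(0)$. Subtract $a$ from $X_k$. Differentiating twice then gives $\mathbb E[S_kS_k^{\mathsf T}]=k\Sigma+O(1)$, with $\Sigma=\nabla^2\Lambda(0)$.

Suppose $\Sigma v=0$. Then $v\cdot S_k$ is bounded in $L^2$, so $\mathbb Ee^{itv\cdot S_k}=1+O(t)$ uniformly in $k$. By (2.2), for small real $t$ all large powers of $e^{\Lambda(itv)}$ lie within $1/2$ of $1$. This forces $\Lambda(itv)=0$. By analyticity and (2.2), $v\cdot S_k$ has a bounded exponential moment. Thus the component of $S_k$ in $\ker\Sigma$ satisfies (i) with $W=0$.

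To prove (i), we may therefore project on the range of $\Sigma$ and change coordinates. We assume that
$$a=0,\qquad\Sigma=I,\qquad\nabla\Lambda(z)=z+O(|z|^2).$$

Let $\eta_0$ be the constant of Lemma 2 below, valid in dimensions $d$ and $2d$. Fix $\delta\le1/10$ such that (2.1) holds on $D_{7\delta}$ and, for $z,w\in D_{6\delta}$ and all $t$,
$$|\nabla\Lambda(z)-z|\le\frac{\eta_0|z|}{100},\qquad|\pi_z(h_w)-1|\le\frac12,\qquad|\mathbb Eh_z(\xi_t)-1|\le\frac12. \tag{2.3}$$
Put
$$\chi(z,w)=\log\pi_z(h_w).$$

### The noisy process

We will choose a small constant $\varepsilon$ and then a large constant $A$. Let $n\ge2$ and $s\ge A\log n$. Put
$$L=\lceil s/\varepsilon^2\rceil,\qquad N=2^JL,$$
where $J\ge1$ is minimal with $N\ge n$.

Call a quantity, or an event, *negligible* if it, or its probability, is at most $CN^Ce^{-cs}$, with $C,c$ independent of $A,n,s$. Since $N\le2\max(n,L)$, such a bound is at most $e^{-cs/2}$ when $A$ is large. We will freely take unions of $O(N^2)$ negligible events.

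Let $U_t$ be i.i.d. $\mathcal N(0,sI)$ vectors, independent of the process, and set
$$Y_t=S_{L+t}+U_t,\qquad t\in\{0,L,2L,\dots,N\}.$$
By (2.2) and Chernoff's bound, for $k\le2\ell$,
$$\mathbb P(|S_{t+k}-S_t|>u)\le C\exp\big(-c\min(u^2/\ell,u)\big). \tag{2.4}$$
The same bound holds for increments of $Y$ when $\ell\ge s$.

For $\ell\in\{L,2L,4L,\dots,N\}$, an *$\ell$-partition* is a sequence $0=t_0<\dots<t_r=N$ whose gaps $\ell_k=t_k-t_{k-1}$ lie in $\{\ell,2\ell\}$. We write
$$y_k=Y_{t_k}-Y_{t_{k-1}},\qquad b=b(\ell)=\sqrt{s/\ell}\le\varepsilon .$$
By (2.4), the event $|y_k|>c'b\ell$ is negligible for each fixed $c'>0$.

## 3. The joint density

Fix an $\ell$-partition, and let $p(y\mid\xi_0)$ be the conditional density of $y=(y_1,\dots,y_r)$. Define
$$\kappa(z,w)=\exp\big(\chi(z,w)+s(z-w)^2/2\big)$$
and
$$q(y)=(2\pi)^{-dr}\int_{|\theta_1|,\dots,|\theta_r|\le\delta}\ \prod_{k=1}^re^{\ell_k\Lambda(z_k)-z_k\cdot y_k}\prod_{k=0}^r\kappa(z_k,z_{k+1})\,d\theta, \tag{3.1}$$
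where $z_k=i\theta_k$ and $z_0=z_{r+1}=0$.

**Lemma 1.** *The quantity $\displaystyle\mathbb E\int_{\max|y_k|\le N}|p(y\mid\xi_0)-q(y)|\,dy$ is negligible.*

*Proof.* Let $p_U$ be the density of $U_0$. For a function $f(x,u)$, put
$$|f|_k=\mathbb E\int|f(\xi_{L+t_k},u)|\,du,\qquad (Q_kf)(x,u)=p_U(u)\,\mathbb E_xf(\xi_{\ell_k},\,u+y_k-S_{\ell_k}).$$
By Fubini's theorem,
$$\int|Q_kf|_{k-1}\,dy_k\le|f|_k. \tag{3.2}$$
Set $f_r(x,u)=p_U(u)$ and $f_{k-1}=Q_kf_k$. Then $f_k$ is the joint density of $(U_{t_k},y_{k+1},\dots,y_r)$ given $\xi_{L+t_k}=x$.

Suppose $u\mapsto f(\cdot,u)$ is a $\mathcal B$-valued Schwartz function, and write $\hat f(\theta)=\int e^{i\theta\cdot u}f(\cdot,u)\,du$. Fourier inversion gives, almost everywhere,
$$Q_kf=\frac{p_U(u)}{(2\pi)^d}\int_{\mathbb R^d}e^{-i\theta\cdot(u+y_k)}P_{i\theta}^{\ell_k}\hat f(\theta)\,d\theta .$$
For large $\theta$ we regard $P_{i\theta}^{\ell_k}$ only as a contraction between the relevant $L^1$ spaces. Define the approximation
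$$\widetilde Q_kf=\frac{p_U(u)}{(2\pi)^d}\int_{|\theta|\le\delta}e^{-i\theta\cdot(u+y_k)}e^{\ell_k\Lambda(i\theta)}\pi_{i\theta}(\hat f(\theta))\,h_{i\theta}\,d\theta . \tag{3.3}$$
This is again a $\mathcal B$-valued Schwartz function. Its Fourier transform at $\theta'$ is obtained by replacing $p_U(u)e^{-i\theta\cdot u}$ with $e^{-s|\theta-\theta'|^2/2}$. Introduce the norm
$$\|f\|_*=\sup_\theta e^{s(|\theta|-\delta)_+^2/2}\,\|\hat f(\theta)\| .$$
We claim that, with $\omega=Ce^{-cs}$ and uniformly in $y_k$,
$$|(Q_k-\widetilde Q_k)f|_{k-1}\le\omega\|f\|_*,\qquad \|\widetilde Q_kf\|_*\le C_1|f|_k+\omega\|f\|_* . \tag{3.4}$$

For the first inequality, split the frequencies into three ranges.

* On $|\theta|\le\delta$, use (2.1).
* On $\delta<|\theta|\le2\delta$, (2.3) gives $\operatorname{Re}\Lambda(i\theta)\le-\delta^2/4$. Hence $\|P_{i\theta}^{\ell_k}\|\le Ce^{-cs}$.
* On $|\theta|>2\delta$, the $L^1$ contraction bounds the contribution by $K\|f\|_*\int_{|\theta|>2\delta}e^{-s(|\theta|-\delta)^2/2}d\theta$.

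The second inequality is of Doeblin–Fortet type. Apply (2.1) to $g=\hat f(\theta)$, evaluate at $\xi_{L+t_{k-1}}$, and take expectations. The expectation of $P_{i\theta}^{\ell_k}g$ has modulus at most $|f|_k$, and that of $h_{i\theta}$ has modulus at least $1/2$. Therefore
$$\big|e^{\ell_k\Lambda(i\theta)}\pi_{i\theta}(\hat f(\theta))\big|\le2|f|_k+Ce^{-cs}\|f\|_*\qquad(|\theta|\le\delta).$$
Inserting this in the Fourier transform of (3.3) proves (3.4).

Now set $\tilde f_r=f_r$ and $\tilde f_{k-1}=\widetilde Q_k\tilde f_k$. Let $e_k$ and $m_k$ be the integrals of $|f_k-\tilde f_k|_k$ and $\|\tilde f_k\|_*$ over $|y_{k+1}|,\dots,|y_r|\le N$. Then $e_r=0$ and $m_r\le K$. With $V=(2N)^d$, (3.2) and (3.4) give
$$e_{k-1}\le e_k+V\omega m_k,\qquad m_{k-1}\le C_1V(1+e_k)+V\omega m_k .$$
We may assume $C_1\ge\max(K,1)$ and, since $A$ is large, $4C_1NV^2\omega\le1$. Downward induction then yields
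$$m_k\le4C_1V,\qquad e_k\le4C_1V^2\omega\,(r-k)\le1 .$$

Finally, put $g_y=\int\tilde f_0(\cdot,u)\,du$. In the norm of the lemma, $p(y\mid\xi_0)$ is within $e_0$ of $P_0^Lg_y(\xi_0)$. The latter is within $K^2\rho^Lm_0$ of $\pi(g_y)$. Iterating (3.3) shows that $\pi(g_y)=q(y)$. ∎

## 4. Saddle point estimates

**Lemma 2.** *For each $m$ there are $\eta_0\in(0,1)$ and $\ell_*$ with the following property. Let $\delta>0$ and $\ell\delta^2\ge\ell_*$. Let $\Theta\subset\mathbb R^m$ be convex, with $\{|\theta|\le\delta\}\subset\Theta\subset\{|\theta|\le2\delta\}$. Let $\Psi$ be holomorphic on $D_{4\delta}\subset\mathbb C^m$, with $|\Psi(z)-z^2/2|\le\eta_0\delta^2$. Then $\Psi$ has a unique critical point $z_*\in D_\delta$, and*
$$\mathcal I:=\int_\Theta e^{\ell\Psi(i\theta)}d\theta=(2\pi/\ell)^{m/2}e^{\ell\Psi(z_*)}(1+\omega),\qquad|\omega|\le\tfrac12 .$$
*If $\Psi=\Psi_w$ depends holomorphically on $w$ in an open set $\mathcal O$, and satisfies the hypothesis throughout $\mathcal O$, then*
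$$\big|\nabla_w\log\mathcal I-\ell\,(\nabla_w\Psi_w)(z_*)\big|\le1/\operatorname{dist}(w,\partial\mathcal O). \tag{4.1}$$

*Proof.* Rescale so that $\delta=1$. By Cauchy's estimates, the first and second derivatives of $\Psi-z^2/2$ are $O(\eta_0)$ on $D_3$. So $z\mapsto z-\nabla\Psi(z)$ is a contraction of the closed unit ball. Its fixed point $z_*$ is $O(\eta_0)$ and is holomorphic in $w$.

Move the contour from $i\Theta$ to $z_*+i\Theta$. By the divergence theorem, the $t$-derivative of $\int_\Theta e^{\ell\Psi(tz_*+i\theta)}d\theta$ is an integral over $\partial\Theta$. There $|\theta|\ge1$, so for $0\le t\le1$,
$$\operatorname{Re}\Psi(tz_*+i\theta)\le-\tfrac12+O(\eta_0)\le\operatorname{Re}\Psi(z_*)-\tfrac14 .$$
The move therefore changes $\mathcal I$ by $O(e^{-\ell/4})\,|e^{\ell\Psi(z_*)}|$. On the new contour, Taylor's formula gives
$$e^{\ell(\Psi(z_*+i\theta)-\Psi(z_*))}=e^{-\ell|\theta|^2/2}+O\big(\eta_0\,\ell|\theta|^2e^{-\ell|\theta|^2/4}\big).$$
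Integrating, $\omega=O(\eta_0)+O(\ell^{m/2}e^{-\ell/4})$, which proves the first claim.

The function $\log(1+\omega)$ is holomorphic in $w$ and bounded by $1$. Cauchy's estimate and $\nabla_z\Psi_w(z_*)=0$ give (4.1). ∎

**Lemma 3.** *The following holds for small $\varepsilon$ and large $A$, with $C$ independent of both. Take an $\ell$-partition with $\ell_k=\ell_{k+1}=\ell$, and write $y_k=v+x$, $y_{k+1}=v-x$. If $|v|$, $|x|$ and all the other $|y_j|$ are at most $b\ell$, then $q\ne0$ and*
$$\Big|\nabla_x\log|q|+\frac{2x}\ell\Big|\le\frac C\ell\Big(1+sb+\frac{|v|^2+|x|^2}\ell\Big). \tag{4.2}$$
*For the one-block partition, with $\ell=N$ and $|y|\le bN$, we have $q\neq0$ and*
$$\Big|\nabla\log|q(y)|+\frac yN\Big|\le\frac CN\Big(1+sb+\frac{|y|^2}N\Big). \tag{4.3}$$

*Proof.* Put $M=\delta^{-1}+\sup_{D_{5\delta}\times D_{5\delta}}|\nabla\chi|$. We may assume $s\ge10M$ and $b\le1/20$. Call a function *admissible* if it is a nonzero constant times $e^\phi$, where $\phi$ is holomorphic on $D_{4\delta}$, $\phi(0)=0$, and
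$$|\nabla\phi(z)-sz|\le M+2sb .$$
This implies $|\nabla\phi|\le s$. The functions $\kappa(\cdot,0)$ and $\kappa(0,\cdot)$ are admissible.

*Step 1: integrating out a block preserves admissibility.* Let $e^\phi$ be admissible and $|y_j|\le b\ell$. For $w\in D_{5\delta}$ consider
$$\mathcal I(w)=\int_{|\theta|\le\delta}\kappa(w,z)\,e^{\ell_j\Lambda(z)-z\cdot y_j+\phi(z)}\,d\theta,\qquad z=i\theta .$$
The phase is $\Psi_w=\Lambda+E_w/\ell_j$, where
$$E_w(z)=-z\cdot y_j+\phi(z)+\chi(w,z)+s(w-z)^2/2 .$$
On $D_{4\delta}$ we have $|E_w|\le b\ell+3s$ and $|\nabla_zE_w|\le b\ell+2s$. Since $s=b^2\ell$, (2.3) shows that Lemma 2 applies for small $\varepsilon$. The critical point equation gives $0.99|z_*|\le b+2b^2$, so $|z_*|\le2b$.

Moreover, $\ell_j(\nabla_w\Psi_w)(z_*)=\nabla_w\chi(w,z_*)+s(w-z_*)$. By (4.1), for $w\in D_{4\delta}$,
$$|\nabla\log\mathcal I(w)-sw|\le M+2sb .$$
Thus $\mathcal I$ is admissible, with the same constants. The same argument applies with $\kappa(z,w)$ in place of $\kappa(w,z)$.

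*Step 2: the two remaining blocks.* In (3.1), integrate out $z_1,\dots,z_{k-1}$ from the left and $z_r,\dots,z_{k+2}$ from the right. By Step 1, up to a nonzero factor independent of $x$,
$$q=\iint e^{\ell\Lambda(z)+\ell\Lambda(w)-z\cdot(v+x)-w\cdot(v-x)+E(z,w)}\,d\theta\,d\theta',\qquad z=i\theta,\ w=i\theta',$$
where $E=\phi_-(z)+\phi_+(w)+\chi(z,w)+s(z-w)^2/2$ and $e^{\phi_\pm}$ are admissible. In particular $E(0,0)=0$ and
$$|\nabla E|\le C(1+sb+s|z|+s|w|)\le Cs. \tag{4.4}$$
For small $\varepsilon$, Lemma 2 applies in dimension $2d$ for all complex $x$ with $|x|<\eta_0\delta\ell/100$. For $|x|\le b\ell$, (4.1) gives
$$\nabla_x\log q=-(z_*-w_*)+O(1/\ell).$$
The critical point satisfies
$$\ell\nabla\Lambda(z_*)=v+x-\nabla_zE,\qquad\ell\nabla\Lambda(w_*)=v-x-\nabla_wE .$$
The crude bound in (4.4) gives $|z_*|+|w_*|\le Cb$. The finer bound then gives $|\nabla E(z_*,w_*)|\le C(1+sb)$, and hence $|z_*|+|w_*|\le C(|v|+|x|+1+sb)/\ell$. Using $\nabla\Lambda(z)=z+O(|z|^2)$ and $1+sb\le\ell$, we obtain
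$$z_*-w_*=\frac{2x}\ell+O\Big(\frac{1+sb}\ell+\frac{|v|^2+|x|^2}{\ell^2}\Big).$$
Taking real parts proves (4.2). The proof of (4.3) is the same, with one variable and $E(z)=\chi(0,z)+\chi(z,0)+sz^2$. ∎

## 5. The dyadic coupling

Let $\Phi$ be the standard normal distribution function.

**Lemma 4.** *There are $\eta,C>0$, depending only on $d$, with the following property. Let $R\ge1$, $0\le\alpha\le\eta R$ and $0<\beta\le\eta/R$. Let $f$ be a positive $C^1$ probability density on $[-R,R]^d$ with*
$$|\nabla\log f(\zeta)+\zeta|\le\alpha+\beta|\zeta|^2 .$$
*Let $F_i(\zeta)$ be the conditional distribution function of the $i$-th coordinate given the earlier ones, evaluated at $\zeta$. Then, with $D=C(\alpha+\beta+\beta|\zeta|^2)$,*
$$\Phi(\zeta_i-D)-e^{-R^2/8}\le F_i(\zeta)\le\Phi(\zeta_i+D)+e^{-R^2/8}.$$

*Proof.* Write $\zeta=(\zeta',t,\zeta'')$ with $t=\zeta_i$, and put $a=\alpha+\beta|\zeta'|^2+\beta t^2$. Let $\langle\cdot\rangle$ denote the conditional expectation given $(\zeta',t)$. The divergence theorem gives $\int\operatorname{div}_{\zeta''}(\zeta''f)\,d\zeta''\ge0$. Hence
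$$\langle|\zeta''|^2\rangle\le d+a\langle|\zeta''|\rangle+\beta\sqrt d\,R\,\langle|\zeta''|^2\rangle,$$
and so $\langle|\zeta''|^2\rangle\le C(1+a^2)$. Also $\beta a\le1$ for small $\eta$. The conditional density $f_i$ of $t$ given $\zeta'$ therefore satisfies
$$|(\log f_i)'(t)+t|\le a+\beta\langle|\zeta''|^2\rangle\le\alpha'+\beta't^2,$$
where $\alpha'=C(\alpha+\beta+\beta|\zeta'|^2)$ and $\beta'=C\beta$.

Put $\Delta(t)=2\alpha'+8\beta'+\beta't^2$ and $H(t)=t+\Delta(t)$. For small $\eta$ we have $\Delta\le R/2$ and $H'\ge1/2$ on $[-R,R]$. The function $g=(\Phi\circ H)'$ satisfies
$$(\log g)'=-HH'+\frac{2\beta'}{H'}\le-t-2\beta't^2-\frac\Delta2+4\beta'\le(\log f_i)' .$$
So $f_i/g$ is nondecreasing, and $f_i$ stochastically dominates the normalised restriction of $g$ to $[-R,R]$. The mass of that restriction is at least $1-2\Phi(-R/2)\ge1-e^{-R^2/8}$. This gives $F_i\le\Phi(H(t))+e^{-R^2/8}$. The lower bound follows by reflection. ∎

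**Proposition 5.** *There are $A,C,c>0$ such that, for all $n\ge2$ and $s\ge A\log n$, some standard Brownian motion $W$ satisfies*
$$\mathbb P\Big(\max_{k\le n}|S_k-W_k|>Cs\Big)+\mathbb E\,\big\|\operatorname{Law}(W\mid\xi_0)-\operatorname{Law}(W)\big\|_{TV}\le e^{-cs}.$$

*Proof.* **Construction.** Consider the dyadic subintervals $I$ of $[0,N]$ of length $2\ell$, where $L\le\ell\le N/2$. Write $v_I+x_I$ and $v_I-x_I$ for the increments of $Y$ over the left and right halves of $I$. Put
$$\zeta_\varnothing=(Y_N-Y_0)/\sqrt N,\qquad\zeta_I=\sqrt{2/\ell}\;x_I .$$
These variables have a positive joint density. List them with $\zeta_\varnothing$ first, then by decreasing length of $I$, then from left to right, then by coordinate.

Apply to each scalar its conditional distribution function given the earlier scalars, and then apply $\Phi^{-1}$. This produces independent standard Gaussian vectors $Z_\varnothing$ and $Z_I$. Let $W_0=0$ and $W_N=\sqrt NZ_\varnothing$, and give $W$ the midpoint displacement $\sqrt{\ell/2}\,Z_I$ on $I$. Complete the path with independent Brownian bridges and an independent continuation. By Lévy's construction, $W$ is a standard Brownian motion.

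It depends only on the finest increments of $Y$ and on independent randomness. Since $q$ does not depend on $\xi_0$, Lemma 1 and (2.4) show that the total variation term is negligible.

**One interval.** Fix $I$, of length $2\ell$. Take the $\ell$-partition with gaps $\ell$ up to the right endpoint of $I$, and gaps $2\ell$ afterwards. The variables listed before $\zeta_I$ carry exactly the same information as $v_I$ together with the increments $y_j$ outside $I$.

Put $R=\sqrt{s/d}$. Let $G$ be the set on which $|v_I|$ and all these $|y_j|$ are at most $b\ell$, and $\zeta_I\in[-R,R]^d$. On $G$ we also have $|x_I|\le b\ell$. The complement of $G$ is negligible. By Lemma 1, the unconditional density of $y$ is at negligible $L^1$ distance from $|q|1_G$.

Consider the conditional density of $\zeta_I$, given the earlier variables, under $|q|1_G$. By Lemma 3 it satisfies the gradient bound of Lemma 4 with
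$$\alpha=C\ell^{-1/2}\big(1+sb+|v_I|^2/\ell\big),\qquad\beta=C\ell^{-1/2}.$$
Both $\alpha/R$ and $\beta R$ are $O(b)$, so Lemma 4 applies for small $\varepsilon$.

We transfer its conclusion to the true law. For a probability density $p(w,t)$ and an integrable $\tilde p\ge0$,
$$\int p(w)\,\|p(\cdot\mid w)-\tilde p(\cdot\mid w)\|_1\,dw\le2\|p-\tilde p\|_1,$$
where $\tilde p(\cdot\mid w)=0$ if $\tilde p(w,\cdot)$ has zero mass. Apply this to the marginals up to the $i$-th coordinate of $\zeta_I$, and use Markov's inequality. For some $c_1>0$, outside a negligible event,
$$\Phi(\zeta_{I,i}-D)-2e^{-c_1s}\le\Phi(Z_{I,i})\le\Phi(\zeta_{I,i}+D)+2e^{-c_1s}.$$
Discard also the negligible event $|Z_{I,i}|>\frac12\sqrt{c_1s}$. Moving $Z_{I,i}$ by $1/N$ in either direction then changes $\Phi(Z_{I,i})$ by at least $(2\pi)^{-1/2}N^{-1}e^{-c_1s/2}$. This exceeds $2e^{-c_1s}$ for large $A$. Hence $|Z_{I,i}-\zeta_{I,i}|\le D+1/N$.

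Consequently, outside a negligible event, every $I$ satisfies $|v_I|,|x_I|\le b\ell$ and
$$\big|x_I-\sqrt{\ell/2}\,Z_I\big|\le C\Big(1+sb+\frac{|v_I|^2+|x_I|^2}\ell\Big), \tag{5.1}$$
with $C$ independent of $\varepsilon$. In the same way, (4.3) gives $|Y_N-Y_0-W_N|\le Cs$.

**Summing over scales.** Fix a grid point $t$ and a chain of dyadic intervals $[0,N]=I_0\supset\dots\supset I_{J-1}$ containing it. Let $l_j=2^{-j-1}N$ be their half-lengths, and write $v_j,x_j,Z_j,b_j$ for the associated quantities. The $b_j$ form a geometric sequence, so $\sum_jb_j\le4\varepsilon$. Also $J\le s$ for large $A$.

The value $Y_t-Y_0$ is a linear combination of $Y_N-Y_0$ and the $x_j$, with coefficients in $[0,1]$. The value $W_t$ is the same combination of the corresponding Gaussian variables. So (5.1) gives
$$|Y_t-Y_0-W_t|\le Cs+C\sum_j\frac{|v_j|^2+|x_j|^2}{l_j}. \tag{5.2}$$

Since $(|v_j|^2+|x_j|^2)/l_j\le\varepsilon(|v_j|+|x_j|)$, for small $\varepsilon$ (5.1) implies
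$$|x_j|\le\tfrac1{10}|v_j|+C\sqrt{l_j}\,\big(|Z_j|+1+\sqrt s\,b_j^2\big).$$
We now fix $\varepsilon$. Put $u_j=|v_j|/\sqrt{l_j}$. Since $v_{j+1}=(v_j\pm x_j)/2$ and $1.1/\sqrt2<0.8$,
$$u_{j+1}\le0.8\,u_j+C\big(|Z_j|+1+\sqrt s\,b_j^2\big),\qquad u_0\le\sqrt s .$$
Taking $\ell^2$ norms shows that the sum in (5.2) is at most $C\big(s+\sum_j|Z_j|^2\big)$. Furthermore,
$$\mathbb E\exp\Big(\tfrac14\sum_j|Z_j|^2\Big)=2^{dJ/2}\le N^d,$$
so the event $\sum_j|Z_j|^2>s$ is negligible. Hence $|Y_t-Y_0-W_t|\le Cs$ at all grid points, outside a negligible event.

Finally, outside a negligible event, all the $|U_t|$ are at most $s$, and so are all increments of $S$ and $W$ over integer intervals of length at most $L$ in $[0,N+L]$. This gives $\max_{k\le n}|S_k-W_k|\le Cs$. Fixing $A$ large completes the proof. ∎

## 6. Proof of Theorem A

The coupling in Proposition 5 depends on $s$. The next lemma removes this dependence. Using expansion to improve an almost perfect matching is an idea familiar from graph theory; see [LN].

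Give $(\mathbb R^d)^n$ the norm $\|x\|=\max_k|x_k|$. Let $\nu$ be the law of $(W_1,\dots,W_n)$ for a standard Brownian motion. Write $B^r=B+\{\|x\|\le r\}$.

**Lemma 6.** *Let $\mu$ be a probability measure such that $\mu(B)\le\nu(B^r)+Ve^{-c_0r}$ for all open $B$ and all $r\ge0$. Put $\lambda=\min(c_0/4,1/2)$. Then some coupling of $\mu$ and $\nu$ satisfies*
$$\mathbb Ee^{\lambda\|x-y\|}\le2V+C\sqrt n,$$
*where $C$ is absolute.*

*Proof.* By Kantorovich duality [V, Theorem 5.10], it suffices to bound $\int\psi\,d\mu-\int f\,d\nu$ for bounded continuous functions with $\psi(x)-f(y)\le e^{\lambda\|x-y\|}$. Put
$$g(y)=\min_{\|y'-y\|\le1}f(y').$$
After subtracting a common constant from $\psi$ and $f$, we may assume that $g$ has $\nu$-median $0$. Note that $\psi(x)\le g(y)+2e^{\lambda\|x-y\|}$.

Given $t\in\mathbb R$, choose $r$ with $e^{\lambda r}=\sqrt{1+|t|}$. On $\{\psi>t\}^r$ we have $t-g<2\sqrt{1+|t|}$, which implies $t<g+5\sqrt{1+|g|}$. Hence
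$$\mu(\psi>t)\le\nu\big(g+5\sqrt{1+|g|}>t\big)+V(1+|t|)^{-2}.$$
Integrating in $t$,
$$\int\psi\,d\mu\le\int\big(g+5\sqrt{1+|g|}\big)\,d\nu+2V. \tag{6.1}$$

The unit ball of $\|\cdot\|$ contains the Cameron–Martin ball of radius $n^{-1/2}$. The Gaussian isoperimetric inequality therefore gives
$$\nu(B^1)\ge\Phi\big(\Phi^{-1}(\nu(B))+n^{-1/2}\big)\ge\nu(B)+cn^{-1/2}\min\big(\nu(B),1-\nu(B)\big).$$
Apply this to $B=\{g>t\}$, for which $B^1\subset\{f>t\}$, and integrate in $t$:
$$\int f\,d\nu\ge\int g\,d\nu+cn^{-1/2}\int|g|\,d\nu. \tag{6.2}$$
Subtract (6.2) from (6.1), and use $5\sqrt{1+u}-cn^{-1/2}u\le C\sqrt n$ for $u\ge0$. ∎

**Proof of (i).** Let $\mu_x$ be the law of $(S_1,\dots,S_n)$ given $\xi_0=x$. Condition Proposition 5 on $\xi_0$. For each integer $r\ge0$ we obtain a function $\epsilon_r\ge0$ such that, for almost every $x$ and every open $B$,
$$\mu_x(B)\le\nu(B^r)+\epsilon_r(x),\qquad\mathbb E\epsilon_r(\xi_0)\le n^Ce^{-2c_0r}.$$
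For $r$ below a fixed multiple of $\log n$, take $\epsilon_r=1$.

Thus Lemma 6 applies to $\mu_x$ with $V(x)=\sum_re^{c_0(r+1)}\epsilon_r(x)$, and $\mathbb EV(\xi_0)\le Cn^C$. Optimal couplings for a continuous nonnegative cost can be chosen measurably in $x$ [V, Corollary 5.22]. Use them to generate $W$ from $(\xi_0,X_1,\dots,X_n)$ and an independent uniform variable. The conditional law of $W$ given $\xi_0$ is Wiener measure, so $W$ is independent of $\xi_0$. Together with the reductions of §2, this proves (i).

**Proof of (ii) and (iii).** Cut time at the points $n_j=2^{2^j}$. The process restarted at a deterministic time satisfies (H) with the same constants. Apply the construction above on each block, using fresh uniform variables.

Each Brownian piece is independent of the initial state of its block. By the Markov property it is independent of everything that precedes the block, including the earlier pieces. So the pieces are independent and concatenate to a Brownian motion.

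By (i) and the Borel–Cantelli lemma, the maximal error on the $j$-th block is eventually at most $C2^j$. For $n_{j-1}<n\le n_j$, the accumulated error is at most $C2^{j+1}+O(1)$, and $2^j\le2\log_2n$. This proves (ii).

For (iii), use the blocks $(-n_j,-n_{j-1}]$. The same argument shows that their Brownian pieces are independent. Read each piece backwards, which at most doubles its error, and concatenate. ∎

## 7. Proofs of Theorem B and Corollary C

### Unbounded observables of Gibbs–Markov maps

Let $F$ be Gibbs–Markov, and let $\mathcal B$ be the algebra of Lipschitz functions, with norm $\|f\|=\sup|f|+\operatorname{Lip}f$. It is standard that $\|J_a\|\le Cm(a)$ and that $\mathcal L$ has a spectral gap on $\mathcal B$; see [MN1, §2].

**Proposition 7.** *Let $\psi:\Omega\to\mathbb R^d$ have mean zero. Let $H>0$ be constant on partition elements, with $\|\psi\circ g_a\|\le H(a)$. If $H$ satisfies the moment condition in (a) or (b) of Theorem B, then the Birkhoff sums of $\psi$ satisfy the ASIP with the corresponding rate.*

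*Proof.* We have $\|\mathcal L\psi\|\le C\,\mathbb EH$. By the spectral gap, the asymptotic covariance $\Sigma$ exists and
$$\|\Sigma\|\le C\,\mathbb EH^2. \tag{7.1}$$
In directions where $\Sigma$ vanishes, $\psi$ is the coboundary of a bounded function [MN1, Corollary 2.3]. We may therefore assume that $\Sigma$ is invertible.

*Choice of parameters.* We choose block endpoints $n_j$, target errors $r_j$, truncation levels $M_j$ and integers $\sigma_j$ such that
$$\sum_jn_jr_j^{-k}\,\mathbb E[H^k;H>M_j]<\infty\qquad(k=0,1,2), \tag{7.2}$$
$$\sup_j\mathbb E[H^2e^{H/\sigma_j};H\le M_j]<\infty. \tag{7.3}$$
Only large $j$ matter.

In case (a), take $n_j=2^{2^j}$, $r_j=(\log n_j)^{1/\gamma}$, $M_j=C_0r_j$ and $\sigma_j=\lceil C_0M_j^{1-\gamma}\rceil$, with $C_0$ large. Then (7.2) holds. So does (7.3), uniformly for large $C_0$, because $H/\sigma_j\le H^\gamma/C_0$ when $H\le M_j$. Here $\sigma_j\log n_j=O(r_j)$.

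In case (b), take $n_j=2^j$ and $r_j=n_j^{1/p}$. By Fubini's theorem, (7.2) holds with $M_j=\epsilon r_j$ for every fixed $\epsilon>0$. It therefore holds with $M_j=\epsilon_jr_j$ for some $\epsilon_j\to0$ with $\epsilon_j\ge1/j$. Put $\sigma_j=\lceil M_j/((p-2)\log M_j)\rceil$. Since $u/\log u$ increases for $u\ge e$, we have $e^{H/\sigma_j}\le C+H^{p-2}$ when $H\le M_j$. This gives (7.3). Here $\sigma_j\log n_j=o(r_j)$.

*Truncation.* Let $\psi_j$ be $\psi1_{H\le M_j}$ minus its mean, and let $\Sigma_j$ be its asymptotic covariance. By (7.2) with $k=0,1$, replacing $\psi$ with $\psi_j$ on the block $[n_{j-1},n_j)$ changes its partial sums by $o(r_j)$ almost surely. Applying (7.1) to $\psi-\psi_j$ and using the Cauchy–Schwarz inequality gives $\|\Sigma-\Sigma_j\|^2\le C\,\mathbb E[H^2;H>M_j]$. Since $\Sigma$ is invertible, also
$$\|\Sigma^{1/2}-\Sigma_j^{1/2}\|^2\le C\,\mathbb E[H^2;H>M_j]. \tag{7.4}$$

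*Rescaling.* Put $P_z=\mathcal L(e^{z\cdot\psi_j}\,\cdot\,)$ and $H_j=H1_{H\le M_j}+\mathbb EH$. For $|z|<1/\sigma_j$, the algebra property and (7.3) give
$$\|P_z-\mathcal L\|\le C\,\mathbb E\big(e^{|z|H_j}-1\big)\le C/\sigma_j .$$
This is as small as we wish for large $j$ and $C_0$. The leading eigenvalue of $P_z$ is therefore
$$1+\int(e^{z\cdot\psi_j}-1)\,dm+O(\|P_z-\mathcal L\|^2)=1+O(\sigma_j^{-2}),$$
where we used $\int\psi_j\,dm=0$ and (7.3). It follows that
$$\|P_z^k\|\le C\qquad(k\le\sigma_j^2,\ |z|<1/\sigma_j). \tag{7.5}$$

Observe the chain of inverse branches every $\sigma_j^2$ steps, and divide the sums by $\sigma_j$. The resulting Markov additive process has operators $(P_{z/\sigma_j})^{\sigma_j^2}$ and covariance $\Sigma_j\to\Sigma$. By (7.5) it satisfies (H) with constants independent of $j$.

Apply Theorem A(i) to this process inside the $j$-th block, and undo the scaling. Intermediate times, and the last fewer than $\sigma_j^2$ steps, are controlled by (7.5) and Chernoff's bound. We obtain a Brownian piece with covariance $\Sigma_j$ whose maximal error is at most $C\sigma_j\log n_j$, with probability at least $1-1/n_j$. As in the proof of Theorem A(iii), the pieces are independent.

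Multiply the $j$-th piece by $\Sigma^{1/2}\Sigma_j^{-1/2}$. By Doob's inequality, (7.4) and (7.2) with $k=2$, this changes it by $o(r_j)$ almost surely. Now concatenate the pieces. Since $r_j$ grows geometrically, the accumulated error has the required order. ∎

### Time change

The Poisson comparison in the next proof is due to Merlevède and Rio [MR]; see also [BS].

**Lemma 8.** *Let $(\Omega,F,m)$ be an ergodic probability-preserving system, and let $h$ be an integrable roof with $\inf h>0$ and mean $\bar h$. Let $\varphi$ be a bounded mean-zero $\mathbb R^d$-valued function on the suspension, and put $\psi(x)=\int_0^{h(x)}\varphi(x,u)\,du$. Suppose that $(\psi,h-\bar h)$ satisfies the ASIP with one of the rates in Theorem B. Then the time integral of $\varphi$ satisfies the ASIP with the same rate, under the invariant probability of the suspension.*

*Proof.* Write $\mathcal E(t)$ for any error that is almost surely of the given order. This includes $O(\log t)$. First start on the base, with law $m$. Let $(B,B')$ be the Brownian motion approximating the sums of $(\psi,h-\bar h)$.

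The ASIP implies $h\circ F^k=\mathcal E(k)$. Let $u\sim t/\bar h$ be the number of returns to the base by time $t$. Then the integral of $\varphi$ up to time $t$ equals $B_u+\mathcal E(t)$, and
$$\bar hu+B'_u=t+\mathcal E(t). \tag{7.6}$$
Almost surely, Brownian increments between times $u,u'\le Ct$ are uniformly $O(\sqrt{|u-u'|\log t}+\log t)$. Hence any other solution $u'=O(t)$ of (7.6) satisfies $u-u'=\mathcal E(t)$ and $B_u-B_{u'}=\mathcal E(t)$.

If $B'=0$, take $u'=t/\bar h$. Otherwise let $\sigma^2$ be the variance of $B'_1$, and write $B=\beta B'+B''$ with $\beta\in\mathbb R^d$ and $B''$ independent of $B'$. Put $\vartheta=\sigma^2/\bar h^2$ and $\lambda=\sigma^2/\bar h$. Over steps of length $\vartheta$, the increments of $\bar hu+B'_u$ have mean $\lambda$ and variance $\lambda^2$.

By the i.i.d. case of Theorem A(ii), there is a Poisson process $\Pi$ of rate $1/\lambda$ whose $j$-th arrival time is $\bar h\vartheta j+B'_{\vartheta j}+O(\log j)$. We construct it from $B'$ and independent randomness, so it is independent of $B''$. Then $u'=\vartheta\Pi(t)$ solves (7.6), and
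$$B_{u'}=\beta\big(t-\lambda\Pi(t)\big)+B''_{\vartheta\Pi(t)}+O(\log t).$$
Apart from the error term, the right side is a centred Lévy process with exponential moments. Theorem A(ii) approximates it by a Brownian motion within $O(\log t)$ at integer times. This suffices because $\varphi$ is bounded.

Under the invariant probability of the suspension, the base point has law $hm/\bar h$. By ergodicity this law agrees with $m$ on invariant sets. The shift-coupling theorem [AT] then couples points $x,x'$ with these two laws so that $F^ix=F^jx'$ for some finite random $i,j$. Since $\varphi$ is bounded, their time integrals differ by $O(1)$ almost surely. ∎

### Proof of Theorem B

Let $T$ be nonuniformly expanding, and put $\psi=\sum_{k<\tau}\varphi\circ T^k$. After lowering the power of the metric if necessary, Proposition 7 applies to $(\psi,\tau-\int\tau\,dm)$ with $H=C\tau$. Lemma 8, with roof $\tau$ and observable $\varphi(T^{\lfloor u\rfloor}x)$, gives the result for $T$.

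For nonuniformly hyperbolic $T$ we use [MN1, Lemma 3.2]. It states that the lift of a Hölder observable to the tower is the sum of the coboundary of a bounded function and a function on the quotient tower that is Lipschitz for a symbolic metric. The argument just given applies to the quotient tower.

For a suspension over $T$, apply the result for maps to $\big(\int_0^h\varphi\,du,\ h-\bar h\big)$, and use Lemma 8 again. ∎

### Proof of Corollary C

1. The transfer operator has a spectral gap on the algebra of Hölder functions, respectively of functions of bounded variation. Apply Theorem A(iii).
2. Markov partitions and Sinai's coboundary lemma reduce the problem to Hölder functions on a one-sided subshift of finite type. In the mixing case the Ruelle operator has a spectral gap [PP], so Theorem A(iii) applies. Lemma 8 handles a cyclic decomposition and the passage to flows.
3. The collision map has a Young tower with exponential tails [Y]. As in [MN2], the reduction to the quotient tower applies to the flight vector and flight time, which are Hölder on the continuity domains of the collision map. The proof of Theorem B gives their joint ASIP with rate $O(\log n)$. Apply Lemma 8 with $\varphi$ equal to the velocity.
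4. Let $\xi_k$ be the direction of $g_k\cdots g_1v$, and let $X_k$ be the increment of the logarithm of its norm. Le Page's theorem [BL, Part A, Chapter V] gives (H) on a space of Hölder functions on projective space. Apply Theorem A(ii). ∎
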